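\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{q}[theo]{Question}
\newcommand{\cM}{\mathcal M}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\WP}{{\rm WP}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\diam}{{\rm diam}}
\newcommand{\dist}{{\rm dist}}

\begin{document}

\title[Bergman kernels and the Weil--Petersson completion]{Bergman kernels and the Weil--Petersson completion of moduli spaces of K\"ahler--Einstein manifolds}
\author{Claude}
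\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Weil--Petersson completion of the moduli space of K\"ahler--Einstein Fano manifolds is the normalization of its K-moduli compactification, and that the Weil--Petersson distance is bi-H\"older equivalent to the algebraic one. The proof uses the lower bound of Bergman kernels at all levels at once. We also determine the Weil--Petersson completion of the moduli space of polarized Calabi--Yau manifolds. As an application, K\"ahler--Einstein Fano manifolds in a holomorphic family approach their Gromov--Hausdorff limit at a polynomial rate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a compact K\"ahler--Einstein manifold of dimension $n$, with $\Ric(\omega)=\lambda\omega$, and let $(L_0,h)$ be a Hermitian holomorphic line bundle with curvature $\omega$. We consider two cases. In the \emph{Fano case}, $\lambda=1$ and $L_0=K_M^{-1}$. In the \emph{Calabi--Yau case}, $\lambda=0$, $K_M$ is trivial and $H^1(M,\cO_M)=0$. Put $V=\int_M\omega^n$ and $\fint f=V^{-1}\int_Mf\omega^n$. All $L^2$-norms are taken with respect to $\fint$. An orthonormal basis $\{s_i\}$ of $H^0(M,L_0^k)$ defines the Bergman kernel
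$$\rho_k=\sum_i|s_i|^2_h .$$

Tian's partial $C^0$-estimate is a uniform positive lower bound for $\rho_k$. It is due to Donaldson--Sun \cite{DS} and Tian \cite{T2} for K\"ahler--Einstein metrics, to Jiang--Wang--Zhu \cite{JWZ} for almost K\"ahler--Einstein metrics and almost K\"ahler--Ricci solitons, and to Liu--Sz\'ekelyhidi \cite{LS} under a lower Ricci bound. It implies that non-collapsed Gromov--Hausdorff limits are projective varieties, and so it leads to a geometric enlargement of moduli spaces.

Let $\cM$ be an irreducible component of the moduli space of K\"ahler--Einstein Fano manifolds, or of polarized Calabi--Yau manifolds. In the first case let $\oM$ be its closure in the K-moduli space. This is a projective variety whose points are the Gromov--Hausdorff limits, with their complex structures \cite{LWX1,Od,SSY,XZ}. In the second case let $\oM$ be the quasi-projective variety obtained by adding the polarized degenerations with canonical singularities \cite{Vi,ZY,Bi}. Let $\hM$ be the normalization of $\oM$. Fix projective embeddings, and let $d$ and $\hat d$ be the chordal distances on $\oM$ and $\hM$. We write $\omega_{FS}$ for the Fubini--Study form on $\oM$, and $M_p$ for the space represented by $p$.

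These descriptions of $\oM$ do not involve the canonical metric of the moduli space. On a smooth dense Zariski open set $\cM_0\subset\cM$, the Weil--Petersson metric $\omega_\WP$ is defined by
$$|v|^2_\WP=\fint|\mu_v|^2,$$
where $\mu_v$ is the harmonic Kodaira--Spencer form of $v$. Let $d_\WP$ be its length distance, which does not change if $\cM_0$ is shrunk. For Riemann surfaces, Masur's theorem \cite{Ma} identifies the Weil--Petersson completion with the Deligne--Mumford compactification. In higher dimensions one asks:

\begin{q}\label{question}
Is the metric completion of $(\cM_0,d_\WP)$ an algebraic variety, and which varieties do its points represent?
\end{q}

In the Fano case, Li--Wang--Xu \cite{LWX2} proved that $\omega_\WP$ extends to $\oM$ with continuous local potentials. This does not decide the question, since a K\"ahler current with continuous potentials can have infinite diameter \cite{GGZ}, and since it does not separate boundary points. In the Calabi--Yau case the problem goes back to C.-L.~Wang \cite{W1,W2}. Tosatti \cite{To} and Takayama \cite{Ta} characterized the one-parameter degenerations at finite distance, and Y.~Zhang \cite{ZY} showed that every point of $\oM$ is at finite distance. Lee \cite{Le} obtained partial results over a base of higher dimension, where a path of finite length need not lie on a holomorphic curve.

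We answer Question \ref{question} in both cases. The main result is the following.

\begin{theo}\label{main}
In the Fano case there are constants $C,a>0$ such that:

i) $\omega_\WP\ge C^{-1}\omega_{FS}$ on $\cM_0$, and near each point of $\oM$ the form $\omega_\WP$ has a potential which is H\"older continuous on a full neighborhood in $\oM$;

ii) for all $p,q\in\cM_0$,
\begin{align}\label{biholder}
C^{-1}\hat d(p,q)^{1/a}\le d_\WP(p,q)\le C\hat d(p,q)^a .
\end{align}
In particular, the Weil--Petersson diameter is finite, and the identity of $\cM_0$ extends to a homeomorphism from the Weil--Petersson completion onto $\hM$.
\end{theo}

The potential $F$ of $\omega_\WP$ is the minimum of the Ding functional, so it can be bounded above by moving a K\"ahler--Einstein potential to a nearby variety. For this we extend holomorphic sections of degree $m$ to a tube of width $m^{-A}$ in a fixed projective space (Section 3). The combination of the partial $C^0$-estimate with Skoda's division theorem appears in \cite{LiC} and \cite[Section 8]{JWZ}. Dividing one degree at a time loses an exponential factor in $m$. We remove a fixed proportion of the degree at each step, and the loss becomes polynomial. The closest earlier use of such ideas is the H\"older estimate of Guo--Ko\l odziej--Song--Sturm \cite{GKSS} for potentials on an individual variety.

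A second difficulty comes from automorphisms. The upper bound for $F$ is one-sided, and its range shrinks near the points where the automorphism group jumps. We remove this defect using the plurisubharmonicity of $F$ and a semialgebraic stratification (Section 6 and the Appendix).

In the Calabi--Yau case we have

\begin{theo}\label{cy}
In the Calabi--Yau case the following hold.

i) There is $C=C(n)$ such that, for all $p,q\in\cM_0$,
$$\diam(M_p)\le Ce^{Cd_\WP(p,q)}\,\diam(M_q).$$

ii) A subset of $\cM_0$ is $d_\WP$-bounded if and only if the diameters of its members are bounded, and if and only if it is relatively compact in $\oM$.

iii) The inequalities (\ref{biholder}) hold on each compact subset of $\hM$, with constants depending on the subset. The identity of $\cM_0$ extends to a homeomorphism from the Weil--Petersson completion onto $\hM$.
\end{theo}

Thus every path of finite Weil--Petersson length converges to a Calabi--Yau variety with canonical singularities, whatever the dimension of $\cM$.

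Theorem \ref{main} also makes the Donaldson--Sun convergence quantitative.

\begin{cor}\label{gh}
In the Fano case there are $C,a>0$ such that
$$d_{GH}(M_p,M_q)\le C\,d(p,q)^a,\qquad\forall~p,q\in\oM .$$
In particular, let $\{M_t\}_{|t|<1}$ be a $\mathbb Q$-Gorenstein family of K-semistable Fano varieties, smooth and K\"ahler--Einstein for $t\neq0$. Let $M_\infty$ be the K-polystable degeneration of $M_0$. Then $d_{GH}(M_t,M_\infty)=O(|t|^a)$. If $M_\infty$ is singular, then $\sup_{M_t}|{\rm Rm}|\ge c|t|^{-2a}$ for some $c>0$ and all small $t\ne0$.
\end{cor}

The paper is arranged as follows. Section 2 states the known results that we use. Section 3 contains the extension of holomorphic sections, and Section 4 the estimates along Weil--Petersson paths. Test metrics on nearby fibers are constructed in Section 5. Theorem \ref{main} is proved in Sections 6 and 7, Theorem \ref{cy} in Section 8, and Corollary \ref{gh} in Section 9.

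\section{Moduli spaces and Weil--Petersson potentials}

In this section we fix notation and recall some known results. Fix $D>0$ and consider the members of $\cM$ of diameter at most $D$. In the Fano case we take $D$ from Myers' theorem, so that all members are included. The letters $C,A$ denote large constants and $c,a$ small positive ones. They may change from line to line and may depend on $D$ and on fixed algebraic choices, but never on the member of $\cM$.

By volume comparison, balls of radius $r\le D$ have volume at least $cr^{2n}$. We use the partial $C^0$-estimate in the following form \cite{ZK} (see also \cite{GSS}): there is an integer $l_0$ such that
\begin{align}\label{partial}
C^{-1}k^n\le\rho_k\le Ck^n\qquad\text{for all multiples $k$ of $l_0$.}
\end{align}
Moser iteration gives (cf. \cite{DS}, \cite[Lemma 3.1]{JWZ})
\begin{align}\label{gradient}
\|s\|_{L^\infty}+k^{-1/2}\|\nabla s\|_{L^\infty}\le Ck^{n/2}\|s\|_{L^2},\qquad s\in H^0(M,L_0^k).
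\end{align}

Let $l\ge(n+1)l_0$ be a sufficiently divisible multiple of $l_0$. Put $L=L_0^l$, $N+1=h^0(M,L)$ and $G=PGL_{N+1}$. We embed the Hilbert scheme of $\PP^N$ in a Grassmannian by means of the forms of a fixed large degree $m_0$. We write $|z-z'|$ for the distance between the corresponding orthogonal projections.

There are a reduced, $G$-invariant, locally closed subvariety $Z$ of the Hilbert scheme and an invariant surjective morphism $\pi:Z\to\oM$. The universal family $\cX\to Z$ is flat, and its fibers $M_z$ are normal and Cohen--Macaulay. Let $\cK^\circ\subset Z$ be the set of members of $\cM$ of diameter at most $D$, embedded by orthonormal bases of $H^0(M,L)$. Its closure $\cK$ is a compact subset of $Z$ \cite{DS,LWX1,ZY}. More precisely:

\smallskip
(F) In the Fano case \cite{LWX1,Od,SSY,Xu}, the $M_z$ are the K-semistable varieties whose K-polystable degenerations lie in $\oM$. Zariski locally on $Z$ one has $\omega_{\cX/Z}^{[-l]}\cong\cO(1)$. Each fiber $\pi^{-1}(p)$ contains a unique closed orbit $O(p)$, which consists of its K-polystable points. The set $\cK$ meets $\pi^{-1}(p)$ in a single $U(N+1)$-orbit, contained in $O(p)$. Hence
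\begin{align}\label{homeo}
\cK/U(N+1)\to\oM\quad\text{is a homeomorphism.}
\end{align}
The metric space $M_p$ depends continuously on $p$ in the Gromov--Hausdorff sense, and its metric and algebraic singular sets coincide \cite{DS}.

\smallskip
(CY) In the Calabi--Yau case \cite{Vi,ZY}, polarizations are taken up to numerical equivalence. The $M_z$ are the degenerations of members of $\cM$ with canonical singularities and trivial canonical sheaf, and $\oM=Z/G$. A degeneration of $L_0$ is an ample $\mathbb Q$-Cartier Weil divisor of fixed volume, and such pairs are bounded \cite{Bi}. So $\hM$ is the same for all sufficiently divisible $l$, and we may increase $l$ when we increase $D$.

\smallskip
We choose $\cM_0$ so that, locally over $\cM_0$, its points are represented by a holomorphic family on which the K\"ahler--Einstein metrics vary smoothly \cite{FS,LWX2}. The metrics $h$ then form a Hermitian metric on the relative polarization. Its curvature is nondegenerate on the fibers and so defines horizontal lifts. Along a smooth path $p_t$ in $\cM_0$, horizontal transport identifies the symplectic manifolds, and the Chern connection identifies the line bundles with their connections. We may therefore regard $(M,\omega,L_0,h,\nabla)$ as fixed, while the complex structure $I_t$ and the metric $g_t=\omega(\cdot,I_t\cdot)$ vary. The Kodaira--Spencer form of a horizontal lift is harmonic (cf. \cite{FS,Sc}). Indeed, its divergence is the mixed component of the curvature of the relative canonical bundle, which vanishes by the Einstein equation. Thus
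\begin{align}\label{speed}
\|\dot I_t\|_{L^2}=\|\dot g_t\|_{L^2}=c_n|\dot p_t|_\WP .
\end{align}

Finally we recall the potentials of $\omega_\WP$. In the Fano case, let $\Lambda$ be the Deligne pairing of $n+1$ copies of $\omega_{\cX/Z}^{[-l]}$. Its dual is a positive multiple of the CM line bundle, and a power of $\Lambda$ descends to $\oM$. Choose a generator $\tau$ of this power over an open set $W\subset\oM$. If $M_z$ is smooth, a metric $e^{-\psi}$ on $K_{M_z}^{-1}$ induces a Deligne norm of $\tau(z)$. Let $E_z(\psi)$ be the constant multiple of $-\log\|\tau(z)\|^2$ for which
\begin{align}\label{energy}
E_z(\psi)-E_z(\psi')=\frac1{(n+1)V}\sum_{j=0}^n\int_{M_z}(\psi-\psi')\,\omega_\psi^j\wedge\omega_{\psi'}^{n-j},
\end{align}
where $\omega_\psi=\ddb\psi$. Viewing $e^{-\psi}$ as a volume form, we have the Ding functional
$$\cD_z(\psi)=-E_z(\psi)-\log\int_{M_z}e^{-\psi}.$$
A K\"ahler--Einstein metric minimizes $\cD_z$ among metrics of semipositive curvature \cite{Be}. The minimum defines a function
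\begin{align}\label{F}
F(\pi(z))=\min\cD_z
\end{align}
on $W\cap\cM$, and $\ddb F=\omega_\WP$ on $W\cap\cM_0$ \cite{FS,LWX2}. Here and below we ignore a positive dimensional factor in $\omega_\WP$. In the Calabi--Yau case, a local holomorphic family $\Omega$ of holomorphic volume forms gives the potential \cite{T1}
\begin{align}\label{Fcy}
-\log\|\Omega\|^2,\qquad\|\Omega\|^2=\int_M(\sqrt{-1})^{n^2}\Omega\wedge\overline\Omega .
\end{align}

\section{Estimates for holomorphic sections}

In this section we extend the K\"ahler--Einstein potential, up to a small error, to a tube of polynomial width. Fix $z\in\cK^\circ$, and write $M=M_z$ and $H_m=H^0(M,L^m)$. On $\PP^N$ put $\omega_0=l^{-1}\ddb\log|y|^2$. By (\ref{partial}) and (\ref{gradient}), we have on $M$
$$\omega_0=\omega+l^{-1}\ddb\log\rho_l\le C\omega .$$

\begin{lem}\label{division}
Let $m\ge2$ and $k=\max\{1,\lfloor m/(n+2)\rfloor\}$. Then the multiplication map $H_k\otimes H_{m-k}\to H_m$ has a linear right inverse of norm at most $Ck^{-n/2}$.
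\end{lem}

\begin{proof}
Let $i,j$ be multiples of $l_0$ with $j\ge(n+2)i$, and let $\{s_\alpha\}$ be an orthonormal basis of $H^0(M,L_0^i)$. Since $\Ric(\omega)\ge0$, Skoda's division theorem \cite{Sk} writes each $f\in H^0(M,L_0^j)$ as $f=\sum s_\alpha f_\alpha$, where the $f_\alpha$ are holomorphic and
$$\fint\frac{\sum_\alpha|f_\alpha|^2}{\rho_i^{\,n+1}}\le(n+1)\fint\frac{|f|^2}{\rho_i^{\,n+2}} .$$
By (\ref{partial}), $\sum\|f_\alpha\|^2\le Ci^{-n}\|f\|^2$. If $m\ge n+2$, take $i=kl$ and $j=ml$. If $2\le m\le n+1$, divide $l/l_0$ times with $i=l_0$, which is allowed because $l\ge(n+1)l_0$. The resulting products of $l/l_0$ sections $s_\alpha$ are elements of $H_1$, bounded in number and in norm. In both cases the preimage of least norm depends linearly on $f$.
\end{proof}

Iterating the lemma, we see that the restriction map from forms of degree $m_0$ to $H_{m_0}$ has a right inverse of norm at most $C$. For large degrees we need a finer statement.

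\begin{prop}\label{extension}
There are constants $A,C,c$ such that, for each $m\ge1$, there is a smooth function $u_m$ on the $cm^{-A}$-neighborhood of $M$ in $\PP^N$ with the following properties:

i) $\omega_m:=\omega_0+\ddb u_m\ge0$;

ii) $|\nabla^ju_m|\le Cm^{jA}$ for $0\le j\le3$, with respect to the Fubini--Study metric;

iii) $|u_m+l^{-1}\log\rho_l|\le C/m$ on $M$.
\end{prop}

\begin{proof}
Let $S$ be the unit circle bundle of $L^{-1}$. Define $e_m:S\to H_m^*$ by
$$e_m(x)(s)=m^{-n/2}\langle s,x^{\otimes m}\rangle .$$
Then $|e_m|^2=m^{-n}\rho_{ml}$, so $C^{-1}\le|e_m|\le C$ for all $m$. The map $e_1$ takes values in $H_1^*=\CC^{N+1}$ and induces the embedding of $M$.

Let $k$ be as in Lemma \ref{division}. Transposing the right inverse and multiplying it by $(k(m-k)/m)^{n/2}$, we obtain a linear map $B_m$ such that
\begin{align}\label{recursion}
e_m=B_m(e_k\otimes e_{m-k}),\qquad\|B_m\|\le C .
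\end{align}
The constant does not depend on $m$. Define homogeneous polynomial maps $P_m:\CC^{N+1}\to H_m^*$ of degree $m$ by
$$P_1(y)=y,\qquad P_m(y)=B_m\big(P_k(y)\otimes P_{m-k}(y)\big).$$
Then $P_m\circ e_1=e_m$.

Suppose that $|y-e_1(x)|\le\delta$, and put $\epsilon_m=|P_m(y)-e_m(x)|$. If $\epsilon_k,\epsilon_{m-k}\le1$, then (\ref{recursion}) gives
$$\epsilon_m\le C_1\max\{\epsilon_k,\epsilon_{m-k}\},$$
with $C_1$ independent of $m$. Both $k$ and $m-k$ are at most $\theta m$, where $\theta=1-\frac1{2n+4}$. Choose $A\ge1$ with $C_1\theta^A\le1$. By induction on $m$,
$$\epsilon_m\le m^A\delta\qquad\text{whenever }m^A\delta\le1 .$$
Therefore $C^{-1}\le|P_m|\le C$ on a $cm^{-A}$-neighborhood of $e_1(S)$. The Cauchy estimates hold for maps into a Hilbert space with constants independent of its dimension. They give $|\nabla^jP_m|\le Cm^{jA}$ for $j\le3$, after decreasing $c$. Put
$$u_m([y])=\frac1{lm}\log|P_m(y)|^2-\frac1l\log|y|^2 .$$
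Properties i) and ii) follow. On $M$ we have $u_m+l^{-1}\log\rho_l=(lm)^{-1}\log|e_m|^2$, which proves iii).
\end{proof}

As a first consequence, the embedding is almost degenerate only on a set of small volume. The integration by parts below follows Dinh--Nguyen--Sibony \cite{DNS}.

\begin{lem}\label{jacobian}
Let $\Gamma=\omega_0^n/\omega^n$ on $M$. Then $\int_{\{\Gamma\le\epsilon\}}\omega^n\le C\epsilon^a$ for $0<\epsilon\le1$.
\end{lem}

\begin{proof}
The Gauss equation gives $\Ric(\omega_0)\le(n+1)l\,\omega_0$ on $M$. Hence
$$\ddb\log\Gamma=\Ric(\omega)-\Ric(\omega_0)\ge-C\omega .$$
Put $\chi=\max\{\log\Gamma,1+\log\epsilon\}-\max\{\log\Gamma,\log\epsilon\}$. Then $0\le\chi\le1$, with $\chi=1$ on $\{\Gamma\le\epsilon\}$ and $\chi=0$ on $\{\Gamma\ge e\epsilon\}$. Moreover, $\ddb\chi$ is a difference of two closed positive currents in the class $C[\omega]$.

By Proposition \ref{extension}, $\omega_m=\omega+\ddb w$ on $M$ with $|w|\le C/m$. So
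$$\int_M\chi\,(\omega^n-\omega_m^n)=-\sum_{j=0}^{n-1}\int_Mw\,\ddb\chi\wedge\omega^j\wedge\omega_m^{n-1-j}\le\frac Cm .$$
Also $\omega_m^n\le Cm^{2nA}\Gamma\omega^n$. Thus $\int_M\chi\omega^n\le C/m+Cm^{2nA}\epsilon$. Take $m$ to be the integer part of $\epsilon^{-1/(2nA+1)}$.
\end{proof}

\section{Estimates along Weil--Petersson paths}

In this section we show that the Weil--Petersson metric controls both the projective embedding and the distance function. We use the identifications of Section 2 along a path $p_t$ in $\cM_0$.

\begin{prop}\label{lower}
A path $p_t$ through manifolds of diameter at most $D$ lifts to a path $z_t$ in $\cK^\circ$ with $|\dot z_t|\le C|\dot p_t|_\WP$. In particular, $|\dot p_t|_{FS}\le C|\dot p_t|_\WP$.
\end{prop}

\begin{proof}
The spaces of $I_t$-holomorphic sections of $L$ form a smooth family of subspaces of the fixed Hilbert space $L^2(M,L)$. Choose orthonormal bases $\{s_j(t)\}$ such that $\dot s_j$ is orthogonal to the holomorphic sections. Differentiating $\nabla s_j+\sqrt{-1}\,\nabla s_j\circ I_t=0$, we get
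$$\bar\partial_t\dot s_j=-\tfrac{\sqrt{-1}}2\,\nabla s_j\circ\dot I_t .$$
H\"ormander's estimate, together with (\ref{gradient}) and (\ref{speed}), gives
$$\|\dot s_j\|_{L^2}\le C\|\nabla s_j\|_{L^\infty}\|\dot I_t\|_{L^2}\le C|\dot p_t|_\WP .$$

Let $T_t$ send a form $P$ of degree $m_0$ to $P(s_0,\dots,s_N)\in L^2(M,L^{m_0})$. The Hilbert point $z_t$ is $\ker T_t$. Since the $s_j$ are uniformly bounded, $\|\dot T_t\|\le C|\dot p_t|_\WP$. The nonzero singular values of $T_t$ are at least $c$, by the remark after Lemma \ref{division}. If $P_t\in\ker T_t$ has unit norm, then $T_t\dot P_t=-\dot T_tP_t$. So the component of $\dot P_t$ orthogonal to $\ker T_t$ has norm at most $C|\dot p_t|_\WP$. This bounds $|\dot z_t|$. Finally, the morphism $\pi$ is Lipschitz on the compact set $\cK$.
\end{proof}

\begin{prop}\label{distance}
Let $p_t$, $0\le t\le1$, be a path of Weil--Petersson length $\ell$.

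i) With no diameter assumption, $\diam(M_{p_1})\le Ce^{C\ell}\,\diam(M_{p_0})$, where $C=C(n)$.

ii) If $\ell\le1$ and all the diameters are at most $D$, then $d_{GH}(M_{p_0},M_{p_1})\le C\ell^{1/(4n+2)}$.
\end{prop}

\begin{proof}
All the metrics $g_t$ have the same volume form. Their distances $d_t(x,y)$ are Lipschitz in $t$. At a time of differentiability,
$$|\partial_td_t(x,y)|\le\frac12\int_{\gamma_{xy}}|\dot g_t|,$$
where $\gamma_{xy}$ is a minimal $g_t$-geodesic. Since $\Ric(g_t)\ge0$, the segment inequality of Cheeger--Colding \cite{CC} gives, for almost every $t$,
\begin{align}\label{segment}
\fint\!\!\fint|\partial_td_t(x,y)|\le C(n)\,\diam(g_t)\fint|\dot g_t|\le C(n)\,\diam(g_t)\,|\dot p_t|_\WP .
\end{align}

Let $\bar d_t=\fint\!\fint d_t(x,y)$. By volume comparison, each ball of radius $\diam(g_t)/4$ carries at least the fraction $4^{-2n}$ of the volume. Applying this at two points which realize the diameter, we get
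$$c(n)\,\diam(g_t)\le\bar d_t\le\diam(g_t).$$
Hence $|\partial_t\log\bar d_t|\le C(n)|\dot p_t|_\WP$, which proves i).

For ii), put $f(x)=\fint|d_1(x,\cdot)-d_0(x,\cdot)|$. By (\ref{segment}), $\fint f\le C\ell$. The complement of $Y=\{f\le\ell^{1/2}\}$ has volume at most $C\ell^{1/2}$, so $Y$ is $C\ell^{1/(4n)}$-dense for both metrics. Let $x,x'\in Y$ and $r=\ell^{1/(4n+2)}$. Averaging over the $g_0$-ball $B(x',r)$, we find a point $y$ in it such that
$$|d_1-d_0|(x,y)+|d_1-d_0|(x',y)\le C\ell^{1/2}r^{-2n}=Cr .$$
The triangle inequality gives $|d_1-d_0|(x,x')\le Cr$, and ii) follows.
\end{proof}

\section{Construction of test metrics on nearby fibers}

In this section we treat the Fano case, and use Proposition \ref{extension} to bound the function (\ref{F}) from above.

Fix $z_0\in Z$ over $W$, and an algebraic isomorphism $\omega_{\cX/Z}^{[-l]}\cong\cO(1)$ near $z_0$. Then $\phi_0=l^{-1}\log|y|^2$ is a metric on the anticanonical bundle of each nearby fiber, with curvature $\omega_0$. Let $\nu_z=e^{-\phi_0}$ be its volume form on the smooth part of $M_z$, and put
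$$J=\omega_0^n/\nu_z .$$

The function $J$ extends to a continuous semialgebraic function on the total space. To see this, let $w_I$ be the Wronskians of the sets of $n+1$ homogeneous coordinates. On the relative smooth locus, $w_I^l$ is a section of $\cO(l(n+1)-1)$, and
$$J=c\sum_I|w_I^l|^{2/l}_{FS}.$$
These sections extend to $\cX$, because the family is flat with normal fibers. Since $J$ is positive at the smooth points of each fiber, near $z_0$ we have
\begin{align}\label{supJ}
C^{-1}\le\sup_{M_z}J\le C .
\end{align}

\begin{lem}\label{cycles}
There is a neighborhood $U$ of $z_0$ in $Z$ with the following property. Let $z,z'\in U$ and $\delta=|z-z'|$. Then $M_{z'}$ lies in the $C\delta^a$-neighborhood $\mathcal N$ of $M_z$. For every $(n,n)$-form $\Theta$ on $\mathcal N$ and every bounded Lipschitz function $\chi$ on $[0,\infty)$,
\begin{align}\label{cycle-estimate}
\Big|\int_{M_{z'}}\chi(J)\Theta-\int_{M_z}\chi(J)\Theta\Big|\le C\delta^a\|\chi\|_{C^{0,1}}\|\Theta\|_{C^1(\mathcal N)} .
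\end{align}
Moreover, $|E_{z'}(\phi_0)-E_z(\phi_0)|\le C\delta^a$ if both fibers are smooth.
\end{lem}

\begin{proof}
The forms $\alpha\wedge\bar\alpha$, with $\alpha$ a decomposable $(n,0)$-form, span $\Lambda^{n,n}$. So there are finitely many linear projections $\varpi_j:\PP^N\dashrightarrow\PP^n$, with centers disjoint from $M_{z_0}$, such that the forms $\varpi_j^*\beta$ span $\Lambda^{n,n}$ at each point near $M_{z_0}$. Here $\beta$ is the standard volume form of $\PP^n$. It suffices to treat $\Theta=f\,\varpi^*\beta$ for one such projection $\varpi$. Then
$$\int_{M_z}\chi(J)\Theta=\int_{\PP^n}\Big(\sum_{x\in M_z\cap\varpi^{-1}(y)}\chi(J(x,z))f(x)\Big)\beta(y).$$

Take $U$ small, compact and semialgebraic. The map $\cX\to\PP^n\times Z$ is finite and flat near $z_0$, as the fibers are Cohen--Macaulay. So the zero-cycle $M_z\c\varpi^{-1}(y)$ is a continuous semialgebraic function of $(y,z)$, with values in a symmetric product of $\PP^N$. By the \L ojasiewicz inequality (Lemma \ref{semi} i)), the points of the cycles for $z$ and $z'$ can be matched within distance $C\delta^a$, uniformly in $y$. The same inequality shows that $J$ is H\"older continuous. This proves the first two assertions.

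Let $R_z$ be a local holomorphic choice of the Chow form of $M_z$. The Deligne pairing of $\cO(1)$ is the Chow line bundle, and its Fubini--Study norm is the Mahler measure \cite{ZS}. Thus $E_z(\phi_0)$ is a constant multiple of $\int\log|R_z|^2$, integrated over a product of unit spheres, plus the logarithm of the modulus of a nonvanishing holomorphic function times a constant. For some $a>0$, the integrals $\int|R|^{-a}$ are uniformly bounded for forms $R$ of fixed degree and unit norm. Since
$$\log|R_{z'}|\le\log|R_z|+C(\delta/|R_z|)^a,$$
and symmetrically, the last assertion follows.
\end{proof}

\begin{prop}\label{onesided}
Let $W_0\subset W$ be compact. There are $C,a,\delta_0>0$ such that
\begin{align}\label{upper}
F(\pi(z'))\le F(\pi(z))+C|z-z'|^a
\end{align}
whenever $z\in\cK^\circ\cap\pi^{-1}(W_0)$, $M_{z'}$ is smooth and admits a K\"ahler--Einstein metric, and $|z-z'|\le\delta_0$.
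\end{prop}

The point $z'$ is not assumed to lie in $\cK$. This is essential in the next section.

\begin{proof}
By the compactness of $\cK\cap\pi^{-1}(W_0)$, we may assume that $z$ and $z'$ lie in one neighborhood $U$ from Lemma \ref{cycles}. Let $a_0$ be the exponent in that lemma, and let $\delta=|z-z'|$. Let $m$ be the integer part of $\delta^{-b}$, where $b>0$ is small. If $bA<a_0$ and $\delta_0$ is small, the function $u_m$ constructed for $M_z$ is defined on $\mathcal N$. So $\psi=\phi_0+u_m$ is a smooth metric of semipositive curvature on both fibers. On $M_z$ it differs from the K\"ahler--Einstein metric by a constant plus $O(1/m)$. Hence
\begin{align}\label{almostmin}
\cD_z(\psi)\le F(\pi(z))+C/m,\qquad F(\pi(z'))\le\cD_{z'}(\psi).
\end{align}

We compare the two terms of the Ding functional. By (\ref{energy}), $E(\psi)-E(\phi_0)$ is the integral over the fiber of a constant multiple of $u_m\sum_j\omega_m^j\wedge\omega_0^{n-j}$. This form has $C^1$-norm at most $Cm^{(2n+1)A}$. Lemma \ref{cycles} gives
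\begin{align}\label{Ecompare}
|E_{z'}(\psi)-E_z(\psi)|\le Cm^{(2n+1)A}\delta^{a_0}.
\end{align}

On $M_z$ we have $\nu_z=\kappa\rho_l^{-1/l}\omega^n$ for a constant $\kappa$, and so $J=\kappa^{-1}\rho_l^{1/l}\Gamma$. Since $1\le\sup\Gamma\le C$, (\ref{supJ}) shows that $C^{-1}\le\kappa\le C$. Thus $\int_{M_z}e^{-\psi}\ge c$, and Lemma \ref{jacobian} gives $\nu_z(\{J\le1/m\})\le Cm^{-a}$. Apply (\ref{cycle-estimate}) with $\chi(t)=1/\max\{t,1/m\}$ and $\Theta=e^{-u_m}\omega_0^n$. We get
\begin{align*}
\int_{M_{z'}}e^{-\psi}\ge\int_{M_{z'}}\chi(J)\Theta
&\ge\int_{M_z}\chi(J)\Theta-Cm^{A+2}\delta^{a_0}\\
&\ge\int_{M_z}e^{-\psi}-Cm^{-a}-Cm^{A+2}\delta^{a_0}.
\end{align*}
Take $b=a_0/((4n+2)A)$. Then all the errors here and in (\ref{almostmin}) and (\ref{Ecompare}) are bounded by a positive power of $\delta$. This proves (\ref{upper}).
\end{proof}

\section{Proof of Theorem \ref{main}--I}

In this section we prove part i) of the theorem. The inequality $\omega_\WP\ge C^{-1}\omega_{FS}$ is contained in Proposition \ref{lower}. It remains to show that $F$ is H\"older continuous.

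\smallskip
Step 1. If $z$ and $z'$ both lie in $\cK^\circ$, then (\ref{upper}) holds in both directions. So $F\circ\pi$ extends continuously to $\cK\cap\pi^{-1}(W)$. By (\ref{homeo}), $F$ extends continuously to $W$.

Every point of $\cK$ is a limit of points of $\cK^\circ$. Every point of a closed orbit is a limit of points $\gamma z_i$, with $\gamma\in G$ fixed and $z_i\in\cK^\circ$. Passing to the limit and decreasing $\delta_0$, we see that (\ref{upper}) holds for $z\in\cK\cap\pi^{-1}(W_0)$ and every $z'$ with closed orbit and $|z-z'|\le\delta_0$.

\smallskip
Step 2. We now pass from the Hilbert scheme to $\oM$. The set $\cK$ is not known to be semialgebraic, so we choose a compact semialgebraic set $\cK'$ with $\cK\subset\cK'\subset Z$. Define
$$\eta(p,r)=\sup\big\{\dist(z,O(p'))~:~z\in O(p)\cap\cK',~d(p,p')\le r\big\}.$$
The union of the closed orbits is semialgebraic, by the Tarski--Seidenberg theorem. Hence so is $\eta$.

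For each fixed $p$, we claim that $\eta(p,r)\to0$ as $r\to0$. Choose $z_p\in\cK\cap O(p)$. Since $O(p)$ is closed in $Z$, the set $O(p)\cap\cK'$ is a compact subset of this orbit. So it is contained in $Q\cdot z_p$ for some compact $Q\subset G$. By (\ref{homeo}), there are points of $O(p')$ tending to $z_p$ as $p'\to p$. Translating them by $Q$ proves the claim.

By Lemma \ref{semi} iii), there are $a>0$ and a positive semialgebraic function $\varrho$ on $\oM$ such that $\eta(p,r)\le r^a$ for $r\le\varrho(p)$. We apply Step 1 with $z=z_p$ and a nearby point $z'\in O(p')$. After replacing $\varrho$ by its minimum with a small constant, we obtain
\begin{align}\label{pointwise}
F(p')\le F(p)+Cd(p,p')^a\qquad\text{if $p\in W_0$ and $d(p,p')\le\varrho(p)$.}
\end{align}

\smallskip
Step 3. Let $\sigma:B\to\oM$ be a resolution which is an isomorphism over $\cM_0$. The function $u=F\circ\sigma$ is continuous, and it is plurisubharmonic outside a proper subvariety. So it is plurisubharmonic on $\sigma^{-1}(W)$. In local coordinates given by regular functions on $B$, the map $\sigma$ is Lipschitz and semialgebraic. Thus (\ref{pointwise}) gives the hypothesis of Lemma \ref{psh}, and $u$ is locally H\"older continuous. By Lemma \ref{semi} ii), $F$ is locally H\"older continuous on $W$. This proves i).\qed

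\section{Proof of Theorem \ref{main}--II}

In this section we deduce (\ref{biholder}). The two propositions below apply to both the Fano and the Calabi--Yau case.

\begin{prop}\label{above}
Suppose that near each point of $\hM$ the form $\omega_\WP$ has a potential which is H\"older continuous on a neighborhood in $\hM$. Then $d_\WP$ extends continuously to $\hM\times\hM$, and on each compact set $d_\WP\le C\hat d^{\,a}$.
\end{prop}

\begin{proof}
Let $\sigma:B\to\hM$ be a resolution which is an isomorphism over $\cM_0$. Put $\Sigma=B\setminus\cM_0$ and $e=\dim B$. We first use an argument of Y.~Li \cite{LiY}. In a coordinate ball of $B$, the pulled-back potential $u$ is plurisubharmonic and H\"older continuous, say with exponent $a$. Testing against a cut-off function gives
$$\int_{B(x,r)}\Delta u\le Cr^{2e-2+a}.$$
Fix $p\in\cM_0$ and put $f=d_\WP(p,\cdot)$. Outside $\Sigma$, the function $f$ is locally Lipschitz and satisfies
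\begin{align}\label{slope}
|\nabla f|^2\le C\Delta u
\end{align}
in the Euclidean metric. Since $\Sigma$ has real codimension at least two, the truncations $\min\{f,k\}$ belong to $W^{1,2}$ across $\Sigma$. By Morrey's Dirichlet growth theorem, their $C^{a/2}$-seminorms on a smaller ball are bounded independently of $k$ and $p$. So $d_\WP$ extends to a pseudo-distance on $B$ which is H\"older on compact sets.

Next we show that this pseudo-distance vanishes on the fibers of $\sigma$. Let $\gamma$ be a small holomorphic disc contained in a fiber and in a coordinate ball. Then $u\circ\gamma$ is constant. Choose translates $\gamma_i\to\gamma$ which are not contained in $\Sigma$. Each of them meets $\Sigma$ in a discrete set. On a smaller disc, (\ref{slope}) applied to $\gamma_i^*\omega_\WP$ gives
$$\int|\nabla(f\circ\gamma_i)|^2\le C\int\Delta(u\circ\gamma_i)\le C\,{\rm osc}(u\circ\gamma_i)\longrightarrow0 .$$
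Since $f\circ\gamma_i\to f\circ\gamma$ uniformly, $f\circ\gamma$ is constant. The fibers of $\sigma$ are connected because $\hM$ is normal, so any two points of a fiber are joined by a chain of such discs. Hence $d_\WP$ descends to $\hM$, and Lemma \ref{semi} ii) gives the estimate.
\end{proof}

\begin{prop}\label{below}
Let $p,q$ be joined by a path in $\cM_0$ of Weil--Petersson length $\ell\le1$, along which the diameters are at most $D$. Then $\hat d(p,q)\le C\ell^a$.
\end{prop}

\begin{proof}
The path lies in the compact set $\pi(\cK)$. By Proposition \ref{lower}, its $d$-diameter is at most $C\ell$. We may assume that $\ell$ is small, so that the path lies in one of finitely many relatively compact subsets of affine open sets of $\oM$.

Over such an affine set, $\hM$ is affine, and each of its coordinate functions $w$ satisfies a monic equation, of degree $k$ say, with regular coefficients. Along the path the coefficients vary by at most $C\ell$. So $w$ stays in the union of $k$ discs of radius $C\ell^{1/k}$, centered at the roots of the equation at $p$. The values of $w$ form a connected set, which therefore has diameter at most $2kC\ell^{1/k}$.
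\end{proof}

In the Fano case, Proposition \ref{above} applies by Section 6, and Proposition \ref{below} applies to every path of length at most one. Since $\hM$ is compact, they give (\ref{biholder}). As $\cM_0$ is dense in $\hM$, the completions of $\cM_0$ for $d_\WP$ and for $\hat d$ are both $\hM$. This completes the proof of Theorem \ref{main}.\qed

\section{Proof of Theorem \ref{cy}}

In this section we consider the Calabi--Yau case. Part i) of the theorem is Proposition \ref{distance} i). We do not yet know that the diameters are locally bounded on $\hM$. So we obtain the H\"older continuity of the potential from Hodge theory, building on the one-variable results of \cite{W1} and \cite[Appendix B]{RZ}.

\begin{lem}\label{hodge}
The hypothesis of Proposition \ref{above} holds in the Calabi--Yau case.
\end{lem}

\begin{proof}
There is a smooth variety $B$ with a proper, surjective, generically finite morphism to $\hM$, induced by a flat family of the varieties $M_z$ \cite[Chapter 9]{Vi}. We may assume that the complement of the preimage of $\cM_0$ is a simple normal crossing divisor, given locally by $t_1\cdots t_k=0$. Let $\Omega$ be a local generator of the direct image of the relative canonical sheaf. Integration over a compact part of the smooth locus of the fibers shows that $\|\Omega\|\ge c$.

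We claim that $\|\Omega\|^2$ is H\"older continuous. We may replace the $t_j$ by roots, and so assume that the monodromies are unipotent, with commuting logarithms $N_j$. In a multivalued flat frame, write
$$[\Omega_t]=\exp\Big(\sum_j\frac{\log t_j}{2\pi\sqrt{-1}}N_j\Big)\,v(t),$$
where $v$ is single-valued and holomorphic outside the divisor.

Consider a $t_j$-disc on which the other coordinates are fixed and general. The central fiber has canonical singularities, so $\|\Omega\|$ is bounded on this disc, by Gross's theorem \cite[Appendix B]{RZ}. By Schmid's norm estimates \cite{Sm}, $v$ extends holomorphically over the center. The norm $\|\Omega\|^2$ then grows at least like $|\log|t_j||$ unless $N_jv=0$ at the center \cite{W1}. Consequently $v$ extends holomorphically across the divisor, and $N_jv$ is divisible by $t_j$.

Expand the exponential. Any term containing $\log t_j$ has a coefficient divisible by $t_j$. So $[\Omega_t]$ is H\"older continuous on each product of closed sectors. Since $\|\Omega\|^2$ is a constant multiple of the intersection pairing of $[\Omega_t]$ with its conjugate, the claim follows.

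A power of the Hodge line bundle descends to $\hM$. A local generator of it gives a potential $F$ of $\omega_\WP$ by (\ref{Fcy}), whose pull-back to $B$ is H\"older continuous and plurisubharmonic. This pull-back is constant on the connected components of the fibers, so it descends continuously to the Stein factorization $B'$. The map $B'\to\hM$ is finite, and it is open because $\hM$ is normal. The function is constant on its general fibers, hence on all of them. So $F$ extends continuously to a neighborhood in $\hM$, and it is H\"older by Lemma \ref{semi} ii).
\end{proof}

We now prove ii). A relatively compact subset of $\oM$ is $d_\WP$-bounded, by Lemma \ref{hodge} and Proposition \ref{above}. On a $d_\WP$-bounded set the diameters are bounded, by i). A set with bounded diameters is contained in $\pi(\cK)$ for some $D$, and so it is relatively compact.

For iii), fix a compact subset of $\hM$. The upper bound in (\ref{biholder}) is Proposition \ref{above}. By i) and ii), there is $D$ such that every path of length at most one starting in this subset passes only through manifolds of diameter at most $D$. Proposition \ref{below} then gives the lower bound.

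Thus $d_\WP$ extends to a distance on $\hM$ which induces the usual topology. Its closed bounded sets are compact by ii), so it is complete. Since $\cM_0$ is dense, the theorem follows.\qed

\section{Proof of Corollary \ref{gh}}

By Proposition \ref{distance} ii) and Theorem \ref{main},
$$d_{GH}(M_p,M_q)\le Cd_\WP(p,q)^{1/(4n+2)}\le C\hat d(p,q)^a$$
for $p,q\in\cM_0$. By continuity the estimate holds on $\hM$. The left side is a pseudo-distance on $\oM$, so Lemma \ref{semi} ii) gives the first assertion. The family $\{M_t\}$ induces a holomorphic map from the disc to some $\oM$, which sends $0$ to $M_\infty$. Hence $d_{GH}(M_t,M_\infty)\le C|t|^a$ for small $t$.

Suppose that $M_\infty$ is singular, and put $r=(\sup_{M_t}|{\rm Rm}|)^{-1/2}$. The manifolds $M_t$ are uniformly non-collapsed. So for each $\epsilon>0$ there is $\vartheta>0$, independent of $t$, such that every ball of radius $\vartheta r$ in $M_t$ is $\epsilon\vartheta r$-close to a Euclidean ball. If $d_{GH}(M_t,M_\infty)\le\epsilon\vartheta r$, the same is true in $M_\infty$ with $C\epsilon$ in place of $\epsilon$. For small $\epsilon$, volume convergence and $\epsilon$-regularity (cf. \cite[Lemma 4.1]{JWZ}) then show that $M_\infty$ has no metric singularities. This contradicts (F). Therefore $r\le C|t|^a$, which is the curvature estimate.\qed

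\section{Conclusion}

We have answered Question \ref{question} for Fano and Calabi--Yau manifolds. Two limitations should be noted. First, the exponent $a$ comes from \L ojasiewicz inequalities and is not explicit. Second, we do not treat negative Einstein constant. There the diameter can become infinite at finite Weil--Petersson distance, as it does for Riemann surfaces, and (\ref{partial}) is not available. The continuity of the potentials in that case is proved in \cite{SSW}.

\section{Appendix}

In this appendix we prove the two elementary lemmas used above. We refer to \cite{BCR} for semialgebraic sets.

\begin{lem}\label{semi}
i) Let $f,g\ge0$ be continuous semialgebraic functions on a compact semialgebraic set, with $f=0$ on $\{g=0\}$. Then $f\le Cg^a$.

ii) Let $\sigma:Y\to Y'$ be a continuous semialgebraic surjection between compact semialgebraic sets. Let $\delta$ be a pseudo-distance on $Y'$ with $\delta(\sigma x,\sigma y)\le C|x-y|^a$. Then $\delta(p,q)\le C'|p-q|^{a'}$ for some $a'>0$. In particular, a function on $Y'$ is H\"older if its pull-back is.

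iii) Let $\eta\ge0$ be semialgebraic on $Y\times(0,1]$, with $\eta(p,r)\to0$ as $r\to0$ for each $p$. Then there are $a>0$ and a positive semialgebraic function $\varrho$ on $Y$ such that $\eta(p,r)\le r^a$ for $r\le\varrho(p)$.
\end{lem}

\begin{proof}
Part i) is the \L ojasiewicz inequality \cite[Section 2.6]{BCR}.

For ii), apply i) on $Y\times Y$ to the distance from the fiber product $Y\times_{Y'}Y$ and to $|\sigma x-\sigma y|$. Given $x,y$, this produces $x_1,y_1$ with $\sigma x_1=\sigma y_1$ and
$$|x-x_1|+|y-y_1|\le C|\sigma x-\sigma y|^b .$$
Now use the triangle inequality for $\delta$.

For iii), the graph of $\eta(p,\cdot)$ lies in a plane algebraic curve whose degree is bounded by some $k$ independent of $p$. By Puiseux expansion, $\eta(p,r)=O(r^{1/k})$ for each $p$. Take $a=1/(2k)$, and let $\varrho(p)$ be half the supremum of the admissible radii. This function is semialgebraic by the Tarski--Seidenberg theorem.
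\end{proof}

\begin{lem}\label{psh}
Let $u$ be a continuous plurisubharmonic function on the ball $B_3\subset\CC^e$, and let $\varrho:\overline B_2\to(0,\frac12]$ be semialgebraic. Suppose that
$$u(y)\le u(x)+C|x-y|^a\qquad\text{whenever $x\in\overline B_2$ and $|x-y|\le\varrho(x)$.}$$
Then $u$ is H\"older continuous on $B_1$.
\end{lem}

\begin{proof}
The discontinuities of a semialgebraic function lie in a closed semialgebraic subset of smaller dimension. So there are closed semialgebraic sets $S_0\subset S_1\subset\dots\subset S_k=\overline B_2$ such that $\varrho$ is continuous on $S_0$ and on each $S_j\setminus S_{j-1}$. By compactness and the \L ojasiewicz inequality, for some $A\ge1$,
$$\varrho\ge c\ \text{ on }S_0,\qquad\varrho\ge c\,\dist(\cdot,S_{j-1})^A\ \text{ on }S_j\setminus S_{j-1}.$$

Fix $y\in B_1$ and a small $r>0$. Put $\theta=1/(2A)$ and $r_j=r^{\theta^{k-j}}$, so that $r=r_k<\dots<r_0$. Let $j$ be the least index with $\dist(y,S_j)\le r_j$, and let $x\in S_j$ be a nearest point to $y$. If $j\ge1$, then $\dist(x,S_{j-1})\ge r_{j-1}/2$, and so
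$$\varrho(x)\ge c\,r_{j-1}^A=c\,r_j^{1/2}\ge4r_j .$$
The bound $\varrho(x)\ge4r_j$ also holds if $j=0$. Write $m(s)=\max_{\overline B(y,s)}u$. Then
$$m(3r_j)\le u(x)+C(4r_j)^a\le m(r_j)+Cr_j^a .$$
Since $u$ is plurisubharmonic, $m$ is a convex function of $\log s$. As $r\le r_j\le r^{\theta^k}$, it follows that
$$m(3r)-m(r)\le m(3r_j)-m(r_j)\le Cr^{a\theta^k}.$$
This holds for all small $r$, uniformly in $y$. Summing over the radii $3^{-i}r$ gives $m(r)-u(y)\le Cr^{a\theta^k}$, which is the required estimate.
\end{proof}

\end{document}
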